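\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\Ball{{\tt Ball}}\def\Rib{{\tt Rib}}\def\Pach{{\tt Pach}}
\def\Mix{{\tt Mix}}\def\Pat{{\tt Pat}}
\def\PL{{\rm PL}}\def\Diff{{\rm Diff}}\def\Homeo{{\rm Homeo}}
\def\Conf{{\rm Conf}}\def\conv{\mathop{\rm conv}}\def\res{{\rm res}}
\def\hocolim{\mathop{\rm hocolim}\nolimits}
\def\Mod{{\rm Mod}}\def\bbR{{\mathbb R}}
\def\oP{{\mathcal P}}\def\cH{{\mathcal H}}\def\cE{{\mathcal E}}

\title[Modular envelopes and Pachner moves]{Modular envelopes in higher
dimensions and the relations among Pachner moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

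\begin{abstract}
Our {\bf aim} is to carry the operadic description of surfaces over to
manifolds of higher dimension. For each $n$ we exhibit a type of operad
whose terminal object has the moduli space of closed PL $n$-manifolds as
its derived modular envelope. The main {\bf result} resolves this terminal
object, for $n=3$, by secondary polytopes. It says that the triangulations
of a closed $3$-manifold $M$, the Pachner moves between them and the
secondary polytopes of point configurations in $\bbR^3$ assemble into a
model of $B\Diff(M)$. An {\bf application} is a uniform presentation of the
mapping class groups of all closed $3$-manifolds: the relations among
Pachner moves are generated by commutation and four hexagons.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Markl proved in \cite{markl} that the modular envelope of the terminal
non-$\Sigma$ cyclic operad is the terminal non-$\Sigma$ modular operad,
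whose elements are the isomorphism classes of surfaces. He proposed the
Principle that other geometric objects arise in the same way from other
types of modular operads, and named manifolds of higher dimension among the
candidates. Subsequent work \cite{doubek-markl,kaufmann-lucas} treated
surfaces with additional structure, and the general formalism.

For surfaces there are two deeper facts behind this picture. The
{\em derived\/} envelope is the moduli space of surfaces; this is the ribbon
graph theorem \cite{harer,penner,costello,giansiracusa}. Moreover, the
terminal operad has a small resolution, by associahedra. The moduli space
is therefore built from triangulations, flips, pentagons and so on. This is
why $A_\infty$-algebras govern open string field theory.

In dimension three, any two triangulations of a manifold are related by the
moves $1\leftrightarrow4$ and $2\leftrightarrow3$ \cite{pachner}, see also
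\cite{matveev,piergallini}. The analog of the pentagon equation and of the
higher associahedra is a complete list of relations among these moves, of
relations among the relations, and so on. Our {\bf aim} is to provide this
list.

The main {\bf definitions} are Definitions~\ref{def:rib}
and~\ref{def:pach}. Theorem~\ref{thm:envelope} establishes the Principle,
in its derived form, for closed PL manifolds of every dimension. The main
{\bf result} is Theorem~\ref{thm:main}, the equivalence
\[
\Pach(M)\simeq B\Diff(M)
\]
for closed $3$-manifolds $M$. The space $\Pach(M)$ is assembled from
products of secondary polytopes. Its vertices are the triangulations of $M$
and its edges are the Pachner moves. Configurations of at most $k+4$ points
already give a $k$-connected approximation, whatever $M$ is. The
{\bf application} to mapping class groups is Corollary~\ref{cor:mcg}.

The closest earlier results known to us are the following. Mn\"ev
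\cite{mnev} modelled $B\PL(M)$ by the category of all ball complexes on $M$
and all their subdivisions. We use his theorem, and
Theorem~\ref{thm:envelope} is a refinement of it. In his model a single
morphism may be arbitrarily complicated, so it gives no finite list of
relations. Gaifullin \cite{gaifullin} found generators for the cycles in the
graph of bistellar moves on the $2$-sphere. Kapranov, Kontsevich and
Soibelman \cite{kks} studied the algebra of secondary polytopes for a fixed
configuration in $\bbR^d$. Beck, Losev and Mnev \cite{blm} conjectured that
surfaces have a Pachner complex, locally made of secondary polytopes, with
the homotopy type of the moduli space. Theorem~\ref{thm:main} is a statement
of this kind one dimension higher. Operads indexed by decompositions of
balls resemble the disk-like categories of \cite{morrison-walker}, and
complexes of configurations in general position go back to
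\cite{gelfand-macpherson}.

The core of the proof is that $\Pach(b)$ is contractible for each $3$-ball
$b$. We enlarge this space by allowing some cells to remain undivided. Over
the enlarged space lies a bundle with fibre $b$. A general position argument
shows that removing the undivided cells does not change the homotopy type of
its total space. The lowest homology group of $\Pach(b)$ is detected by a
cocycle supported in these cells, so it must vanish.

\subsection*{Perspectives}
We resolve the terminal operad only in dimension three. The proof uses the
Smale conjecture, in Proposition~\ref{prop:whisker}, and the shellability of
$2$-discs, in Section~\ref{sec:pi1}. In dimension four the groups $\PL(M)$
and $\Diff(M)$ differ. We expect that secondary polytopes then give
$B\Diff(M)$, but we do not prove it.

\subsection*{Notations and conventions}
Homotopical terms applied to a category refer to its classifying space, and
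an {\em equivalence\/} is a weak homotopy equivalence. A {\em triangulation\/}
is a regular cell complex whose cells are simplices. Each simplex is thus
embedded, but two simplices may have the same vertices. The join is denoted
by $*$. The four main categories are listed in Figure~\ref{fig:cats}.

\begin{figure}
\[
\begin{array}{rl}
\Ball,&\mbox{ball complexes and assemblies,}\\
\Rib,&\mbox{ribbon graphs of dimension $n$ and contractions,}\\
\Mix,&\mbox{ribbon graphs of dimension $3$ with free and convex cells,}\\
\Pach,&\mbox{ribbon graphs of dimension $3$ with convex cells only.}
\end{array}
\]
\caption{\label{fig:cats}The categories used in the paper.}
\end{figure}

\subsection*{Assumptions}
We use elementary PL topology \cite{rourke-sanderson} and Quillen's
Theorems A and B \cite{quillen} freely. The other results that we quote are
stated in the Appendix as (A1)--(A7).

\section{Ribbon graphs of dimension $n$}\label{sec:rib}

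A {\em ball complex\/} is a finite regular cell complex whose closed cells
are PL balls. We identify it with its face poset. An {\em assembly\/}
$X\to X'$ is a map of posets under which the preimage of each closed
$d$-cell is a $d$-ball, bounded by the preimage of the boundary of that
cell. In other words, it presents $X$ as a subdivision of $X'$. For a
compact PL $n$-manifold $M$, let $\Ball(M)$ be the category of ball
complexes homeomorphic to $M$ and their assemblies.

For a ball complex $K$, the objects of $\Ball(M;K)$ are the complexes
$X\in\Ball(M)$ with an embedding of $K$ as a subcomplex containing
$\partial X$. Its morphisms are the assemblies that fix $K$ and do not
subdivide its cells.

\begin{definition}\label{def:rib}
A {\em ribbon graph of dimension $n$\/} is a ball complex on an $n$-manifold
whose cells of dimension $<n$, called {\em walls\/}, are simplices. A
{\em contraction\/} is an assembly that subdivides no wall. We denote by
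$\Rib(M;K)\subset\Ball(M;K)$ the subcategory of ribbon graphs and
contractions, and put $\Rib(M):=\Rib(M;\emptyset)$ for closed $M$.
\end{definition}

\begin{example}
The graph in question is the dual one. Each of its vertices is decorated by
a triangulated $(n-1)$-sphere, and the half-edges at the vertex are the
facets of that sphere. A contraction shrinks subgraphs that form balls. For
$n=2$ the decoration is a cyclic order up to reversal, so in the oriented
case we get ribbon graphs in the usual sense.
\end{example}

\begin{definition}
An {\em $n$-cyclic operad\/} $\oP$ is a functor assigning a space $\oP(S)$
to each triangulated $(n-1)$-sphere $S$, together with compositions
$\prod_c\oP(\partial c)\to\oP(\partial X)$. There is one composition for
each ribbon graph $X$ on an $n$-ball, with $c$ running over its $n$-cells.
We require that $X\mapsto\prod_c\oP(\partial c)$ be functorial in
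contractions. The {\em modular envelope\/} $\Mod(\oP)$ is the colimit of
this functor over all closed ribbon graphs. The {\em derived\/} envelope
${\mathbb L}\Mod(\oP)$ is its homotopy colimit.
\end{definition}

The terminal operad $*_n$ consists of one-point spaces.

\begin{theorem}\label{thm:envelope}
For each closed PL manifold $M$ one has $\Rib(M)\simeq B\PL(M)$. Hence
$\Mod(*_n)$ is the set of PL homeomorphism classes of closed $n$-manifolds,
and
\[
{\mathbb L}\Mod(*_n)\simeq\coprod_{[M]}B\PL(M).
\]
\end{theorem}

By Mn\"ev's theorem (A1), this is a consequence of

\begin{proposition}\label{prop:rib}
If the cells of $K$ of dimension $<n$ are simplices, the inclusion
$\Rib(M;K)\subset\Ball(M;K)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $X\in\Ball(M;K)$ and let $K\subset A\subset X$ be a subcomplex. A
{\em patching\/} of $A$ is an assembly $Z\to A$, trivial over $K$, together
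with a partition of the cells of $Z$ into {\em rigid\/} cells and
{\em patches\/}. We require the following.
\begin{itemize}
\item[(i)] The rigid cells form a subcomplex containing $K$, and those
outside $K$ are simplices.
\item[(ii)] Each patch is the set of all cells $\geq z$ for some cell $z$.
It maps isomorphically, preserving dimensions, onto the set of all cells
$\geq\tau$ for some cell $\tau$ of $A$.
\item[(iii)] Two closed cells of a patch meet only in the closures of their
common faces in that patch.
\end{itemize}
By (iii) and the Alexander trick, the closure of a patch is homeomorphic to
the join of $z$ with the link of $\tau$. A morphism of patchings is an
assembly $Z\to Z'$ over $A$ such that each rigid cell of $Z'$ is a single
rigid cell of $Z$. We obtain a category $\Pat(A)$.

We claim that $\Pat(A)$ is contractible. Since $\Pat(K)$ is a point, it is
enough to show that the restriction $\res:\Pat(A\cup\rho)\to\Pat(A)$ is an
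equivalence when a cell $\rho$ is attached to $A$. We apply Theorem A to the
category of pairs $(Y,Z\to\res Y)$, for a fixed $Z\in\Pat(A)$.

Each patch of $Z$ that meets $\partial\rho$ does so in an open ball, whose
boundary is a sphere of rigid simplices. Span this sphere by a cone lying in
$\rho$, and call the cell between the ball and the cone a {\em pillow\/}.
Add the pillow to the patch and declare the cells of the cone rigid. What
remains of $\rho$ is a ball $\rho'$ with rigid boundary. Making the interior
of $\rho'$ a single patch gives an object $Y_0$ that extends $Z$.

Given $(Y,Z\to\res Y)$, we may instead fill $\rho'$ with a copy of the cells
of $Y$ in the interior of $\rho$. Those that belonged to patches now form
patches on their own. This defines an extension $Y^+$ of $Z$, functorially
in $Y$. Merging the cells inside $\rho'$ gives a morphism $Y^+\to Y_0$.
Merging each pillow with the adjacent cell of $\rho'$ gives a morphism
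$Y^+\to Y$. Both are natural, and the claim follows.

An assembly $X\to X'$ induces a functor $\Pat(X)\to\Pat(X')$. It merges the
cells of a patch that lie in the same open cell of $X'$; by the join
description, their union is a ball. Let $T$ be the Grothendieck construction
of $X\mapsto\Pat(X)$. By the claim, the projection $p:T\to\Ball(M;K)$ is an
equivalence.

Merging each patch into one $n$-cell defines $r:T\to\Rib(M;K)$. The
assemblies $X\leftarrow Z\to r(X,Z)$ show that $p$ is homotopic to $r$
followed by the inclusion. Finally, $r$ has a section, because a ribbon
graph is a patching of itself whose patches are its $n$-cells outside $K$.
So $r$ is an equivalence, and so is the inclusion.
\end{proof}

\section{Links and collars}\label{sec:links}

In this section we describe how $\Ball(M;K)$ changes when $K$ is thickened.
Only the frontier of $K$ in $M$ matters for this category. We call a cell
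$\tau$ of the frontier {\em conical\/} if its closed star in the frontier is
a join $\tau*J$.

A complex $X\in\Ball(M;K)$ can be {\em cut\/} at a conical cell $\tau$. Each
cell $y\notin K$ containing $\tau$ corresponds to a cell $\mu$ of the link
of $\tau$. In the order of increasing dimension, we separate off from $y$ a
small join $\tau*\mu$, by inserting the ball $\partial\tau*\mu$. The rest of
$y$ is a ball, by Newman's theorem. We denote the result by $X^\tau$ and
call the union of the small joins its {\em inner part\/}. The construction
is functorial, and there is a natural assembly $X^\tau\to X$.

\begin{lemma}\label{lem:cell}
Let $K'=K\cup e$, where $e$ is an $n$-ball with boundary hemispheres
$\partial_-e=e\cap K$ and $\partial_+e$. Assume that $\partial_-e$ is the
closed star of a conical cell $\tau$ in the frontier of $K$, and that the
complement of $K$ lies on one side of it. Assume also that $\partial_+e$ is
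the closed star of a conical cell $\alpha$ in the frontier of $K'$. Then the
forgetful functor $\Ball(M;K')\to\Ball(M;K)$ is an equivalence.
\end{lemma}

\begin{proof}
We may assume that $e$ is a single cell. For $X\in\Ball(M;K)$ the inner part
of $X^\tau$ is a ball. Merging it into one cell gives a complex $X_\tau$ and
natural assemblies $X\leftarrow X^\tau\to X_\tau$. Divide the merged cell
into $e$ and one more cell. The result $\Psi X$ lies in $\Ball(M;K')$ and
assembles to $X_\tau$. So $\Psi$ is a right homotopy inverse.

If $X$ already contains $K'$, then $\Psi X$ assembles, in $\Ball(M;K')$, to
the complex obtained from $X$ by inserting one extra cell along
$\partial_+e$. In this complex, cut the copy of $X$ at $\alpha$ and merge
the inner part with the extra cell. The result is $X_\alpha$, so $\Psi$ is
also a left homotopy inverse.
\end{proof}

Let $B$ be a part of the frontier of $K$ and $\Pi\subset B$ a subcomplex.
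Assume that $B\setminus\Pi$ is open in the frontier and that the complement
of $K$ lies on one side of it. The {\em collar\/} of $B$ pinched along $\Pi$
has a cell $\kappa\times[0,1]$ for each $\kappa\in B\setminus\Pi$, while the
cells of $\Pi$ are not thickened.

\begin{lemma}\label{lem:collar}
For such a collar $C$, the functor $\Ball(M;K\cup C)\to\Ball(M;K)$ is an
equivalence.
\end{lemma}

\begin{proof}
Take the cells $\kappa\in B\setminus\Pi$ in the order of decreasing
dimension, and each time attach a cone on the closed star of $\kappa$ in the
current frontier. The cofaces of $\kappa$ have already been starred, so
$\kappa$ is conical and Lemma~\ref{lem:cell} applies. The cones form a
collar leading from $B$ to its derived subdivision relative to $\Pi$.

The mirror image of this collar is built from the same cones in the reverse
order, and the lemma applies again. The union of the two collars is a
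subdivision of $C$ with the same ends. It therefore induces a homotopic
functor.
\end{proof}

\begin{proposition}\label{prop:link}
Let $\tau$ be a conical cell that lies in no $n$-cell of $K$, with star
$\tau*J$ and with link $L$ in $M$. The homotopy fibre of the link functor
$\ell:\Ball(M;K)\to\Ball(L;J)$ over $\lambda$ is $\Ball(M;K_\lambda)$, where
$K_\lambda:=K\cup_{\tau*J}\tau*\lambda$.
\end{proposition}

\begin{proof}
Let $i_\lambda:\Ball(M;K_\lambda)\to(\lambda\downarrow\ell)$ be the obvious
functor. Given $X$ and $\lambda\to\ell X$, subdivide the inner part of
$X^\tau$ into $\tau*\lambda$. This defines a functor $\Psi_\lambda$ in the
opposite direction, with a natural transformation
$i_\lambda\Psi_\lambda\to{\rm id}$.

For $f:\lambda'\to\lambda$, the composite
$\Psi_{\lambda'}f^*i_\lambda$ inserts a fixed shell $C_f$. This shell has
one cell for each cell of $\lambda\setminus J$. Its ends are
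$\partial\tau*\lambda'$ and $\partial\tau*\lambda$, pinched together along
$\partial\tau*J$.

The shell $C_{\rm id}$ is a coarsening of a collar. By
Lemma~\ref{lem:collar}, $\Psi_\lambda i_\lambda$ is an equivalence, hence so
are $i_\lambda$ and $\Psi_\lambda$. Now glue $C_f$ to its mirror image,
along either end, and erase the middle level. We get $C_{\rm id}$ for
$\lambda$, or a coarsening of $C_{\rm id}$ for $\lambda'$. So inserting
$C_f$ is an equivalence, and therefore so is $f^*$. Theorem B applies.
\end{proof}

\begin{proposition}\label{prop:whisker}
Let $b$ be a ball of dimension $d\leq3$ with a ball complex on its boundary,
and let $\sigma$ be a simplex of $\partial b$, possibly empty. If $p$ is a
new vertex, then $\Ball(b;\partial b\cup\sigma*p)$ is contractible.
\end{proposition}

\begin{proof}
Assume first that $\sigma=\emptyset$. By Proposition~\ref{prop:link}, our
category is a homotopy fibre of the link functor at $w$,
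\[
\Ball(S^d;\{p,w\})\to\Ball(S^{d-1}).
\]
Cutting at $p$ and $w$ and removing the inner parts gives a complex on
$S^{d-1}\times[0,1]$. Coning off its two ends gives a complex that naturally
assembles to the original one. So the link functor is a homotopy retract of
the functor that restricts complexes on $S^{d-1}\times[0,1]$, with ordered
ends, to one end. The latter is an equivalence by (A1) and (A2).

If $\sigma$ is a facet, the complement of $\sigma*p$ is a ball and the
category has a terminal object. In the remaining case we attach cones at the
proper cofaces of $\sigma$ in $\partial b$, as in the proof of
Lemma~\ref{lem:collar}, and replace $b$ by the smaller ball. This does not
change the homotopy type and makes $\sigma$ conical.

Apply Proposition~\ref{prop:link} at $\sigma$. The base is
$\Ball(L;\partial L\cup p)$ for a ball $L$, which is contractible by the
first case. The fibre has a terminal object, since the complement of
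$\sigma*\lambda$ in $b$ is a ball.
\end{proof}

\section{Secondary polytopes and the Pachner space}\label{sec:pach}

From now on $n=3$. A {\em configuration\/} is a finite subset
$A\subset\bbR^3$ in general position, considered up to affine isomorphisms.
It is {\em solid\/} if $|A|\geq4$. The proper faces of $\conv A$ are
simplices, and $A$ may have points in the interior of $\conv A$.

A {\em subdivision\/} of a solid configuration $A$ is a set of solid subsets
of $A$, its {\em members\/}, whose convex hulls form a polyhedral
subdivision of $\conv A$. Some points may belong to no member. It is
{\em proper\/} if it is not $\{A\}$. We say that $S$ {\em refines\/} $S'$ if
each member of $S$ is contained in a member of $S'$.

A function $h:A\to\bbR$ determines the {\em regular\/} subdivision $S(h)$.
Its members consist of the points lifted by $h$ to the lower facets of the
convex hull of the graph. Regular subdivisions are the faces of the
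secondary polytope, see (A4). A subdivision is {\em iterated regular\/} if
it arises from $\{A\}$ by repeatedly replacing a member by a regular
subdivision of it. This notion, and the coarsening used in the next proof,
are due to Jaume and Rote \cite{jaume-rote}.

\begin{lemma}\label{lem:sub}
Let $A$ be a solid configuration.
\begin{itemize}
\item[(i)] If $S$ is iterated regular and restricts to a subdivision $S|_c$
of $c\subset A$, then $S|_c$ is iterated regular.
\item[(ii)] That a given $S$ be iterated regular is a closed semialgebraic
condition on $A$.
\item[(iii)] The poset of proper iterated regular subdivisions is equivalent
to the boundary $S^{|A|-5}$ of the secondary polytope.
\item[(iv)] For $\emptyset\neq\sigma\subset A$, the poset $T(A,\sigma)$ of
iterated regular subdivisions that have $\sigma$ as a member, or as a face
of a member, is contractible.
\end{itemize}
\end{lemma}

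\begin{proof}
We use induction on $|A|$ throughout.

(i) Let $S(h)$ be the first proper step in the construction of $S$. Then
$S|_c$ refines $S(h|_c)$, whose members have the form $c\cap c'$ with
$c'\in S(h)$. Apply the induction hypothesis to each $c'$.

(ii) The condition is clearly semialgebraic. Let $A_i\to A$, and let a
proper $S$ be iterated regular for each $A_i$, with first step $S(h_i)$.
Normalize the $h_i$ modulo affine functions and pass to a subsequence, so
that $h_i\to h$ with $h$ not affine. Then $S$ refines $S(h)$. Its
restriction to each member of $S(h)$ is iterated regular, by (i) and
induction.

(iii) The functions $h$ such that $S$ refines $S(h)$ form a convex cone. A
relative interior point of it gives the finest regular coarsening $r(S)$.
The map $r$ is order-preserving, and $r(S)$ is proper if $S$ is proper and
iterated regular. So $r$ retracts our poset onto the poset of proper regular
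subdivisions.

(iv) If $\sigma=A$ or $\sigma$ is a face of $\conv A$, then $\{A\}$ is a
largest element. Otherwise $r$ maps $T(A,\sigma)$ to the poset $R$ of proper
regular subdivisions in which $\sigma$ is contained in a member.

These subdivisions correspond to the cones of the secondary fan that make up
the image of $\{h\geq0,\ h|_\sigma=0\}$ modulo affine functions. This image
is a nonzero pointed convex cone, because $\sigma$ lies in no proper face of
$\conv A$. So $R$ is contractible.

Let $S'\in R$ and $\sigma\subset c\in S'$. By (i), the elements of
$T(A,\sigma)$ that refine $S'$ form the product of $T(c,\sigma)$ with posets
having a largest element. We conclude by induction and Theorem A.
\end{proof}

\begin{definition}\label{def:pach}
An object of $\Mix(M;K)$ is a ribbon graph $X\in\Rib(M;K)$ in which each
$3$-cell outside $K$ is either {\em free\/} or {\em convex\/}. A convex cell
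$c$ is equipped with a solid configuration $A(c)$ and an isomorphism of
$\partial c$ with the boundary of $\conv A(c)$.

A morphism $X\to X'$ is a contraction, together with an identification of
the part of $X$ over each convex cell $c'$ with an iterated regular
subdivision of $A(c')$. In particular, that part consists of convex cells.
Objects and morphisms are topologized by moving the configurations.

The {\em Pachner space\/} $\Pach(M;K)$ is the full subcategory of objects
without free cells. We omit $K$ from the notation when $K=\partial M$.
\end{definition}

Declaring all cells free is a functor that receives a natural transformation
from the identity. Together with Proposition~\ref{prop:rib} this gives
\begin{equation}\label{eq:mix}
\Mix(M;K)\simeq\Rib(M;K)\simeq\Ball(M;K).
\end{equation}

\begin{example}
A triangulation is an object whose cells all have four points. A
configuration of five points has two proper subdivisions, and they differ by
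a {\em Pachner move\/}. A move is thus a zigzag $T\to X\leftarrow T'$, and
its five vertices are distinct.

The secondary polytope of six points is a {\em hexagon\/}. Each of its six
edges is a move that omits one of the points. The Gale diagrams, with blocks
of sizes $(4,1,1)$, $(3,2,1)$, $(2,2,2)$ and $(2,1,1,1,1)$, show that there
are four hexagons. They belong to a tetrahedron with two interior points, a
bipyramid with one interior point, the octahedron, and the cyclic polytope
with six vertices.
\end{example}

The following proposition describes the cells of the Pachner space. Let
$\Pach_N\subset\Pach$ consist of the objects whose cells have at most $N$
points.

\begin{proposition}\label{prop:cells}
The inclusion $\Pach_{k+4}(M;K)\subset\Pach(M;K)$ is $k$-connected. The
fundamental groupoid of $\Pach(M;K)$ is generated by the isomorphisms of
triangulations and the Pachner moves, with the following relations.
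\begin{itemize}
\item[(i)] Isomorphisms compose as usual and carry moves to moves.
\item[(ii)] Moves whose supports have disjoint interiors commute.
\item[(iii)] The four hexagons are null-homotopic.
\end{itemize}
\end{proposition}

\begin{proof}
Each non-invertible morphism increases the multiset of the numbers $|A(c)|$,
in the multiset order. So the Pachner space is built in stages. At each
stage, a groupoid of objects $X$ is attached by a mapping cylinder along the
space of their proper refinements.

By Lemma~\ref{lem:sub}, these refinements form a proper semialgebraic
family. Its fibre over $X$ is a join of spheres, equivalent to the boundary
of the product of the secondary polytopes of the cells of $X$. This product
has dimension
\[
e(X):=\sum_c\big(|A(c)|-4\big).
\]
By (A5), the attachment is an $(e(X)-1)$-connected map. This proves the
first claim.

It also shows that only the objects with $e(X)\leq2$ affect the fundamental
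groupoid; by (A4) they are closed under refinement. The space of five-point
configurations with a given Radon partition is a product of open simplices.
So the objects with $e(X)=1$ contribute the moves. Those with $e(X)=2$
contribute the squares and the hexagons.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
For each $3$-ball $b$ with triangulated boundary, $\Pach(b)$ is
contractible. The inclusion $\Pach(M;K)\subset\Mix(M;K)$ is always an
equivalence. In particular, for each closed $3$-manifold $M$,
\[
\Pach(M)\simeq B\Diff(M),
\]
and the map $\Pach_{k+4}(M)\to B\Diff(M)$ is $k$-connected.
\end{theorem}

The spaces $\Pach(b)$ form a $3$-cyclic operad under gluing. The theorem
says that this operad resolves $*_3$, as the associahedra resolve the
terminal operad in dimension two. Combining it with
Proposition~\ref{prop:cells}, we obtain

\begin{corollary}\label{cor:mcg}
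Let $M$ be a closed $3$-manifold. The groupoid generated by the isomorphisms
and Pachner moves between triangulations of $M$, with relations
{\rm(i)--(iii)} of Proposition~\ref{prop:cells}, is equivalent to the
mapping class group $\pi_0\Diff(M)$.
\end{corollary}

The remaining three sections prove Theorem~\ref{thm:main}.

\section{Shellings and the fundamental group}\label{sec:pi1}

Our later arguments are homological, so they need the following complement.

\begin{proposition}\label{prop:pi1}
For each $3$-ball $b$ with triangulated boundary, $\Pach(b)$ is connected
and its fundamental group is abelian.
\end{proposition}

We will push the vertices of the boundary into the interior. Let $T$ be a
triangulation of a compact $3$-manifold $N$, let $v$ be a vertex of
$\partial N$, and let $L$ be its link, a triangulated disc. Different
vertices of $L$ may correspond to the same vertex of $T$.

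A {\em shelling\/} of $L$ is an ordering of its triangles whose initial
segments are discs. Call a triangle $t$ {\em addable\/} to a subdisc $U$ if
$U\cup t$ is a larger disc. A triangle that has an edge on $U$ but is not
addable encloses, together with $U$, a pocket. Passing to smaller and
smaller pockets, we find an addable triangle inside it. So each shelling of
a subdisc extends to $L$.

For a subdisc $U\subset L$ and a new vertex $c$, let $T_U$ be obtained from
$T$ by replacing $v*U$ with
\[
c*U\ \cup\ v*c*\partial U .
\]
Put $T_\emptyset:=T$. Adding a triangle $t$ to $U$ is a Pachner move on the
five vertices of $v*c*t$. A shelling $s$ therefore gives a path $\gamma_s$
from $T$ to $T_L$.

The triangulation $T_L$ is a copy of $T$, with $v$ renamed $c$, glued to the
cap $v*c*\partial L$. This cap does not depend on $T$. Each move $m:T\to T'$
thus induces a move $m_L:T_L\to T'_{L'}$.

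Suppose that $m$ involves $v$, so that it replaces a disc $D\subset L$ with
a disc $D'\subset L'$. Realize its support by five points in $\bbR^3$. Then
$D$ and $D'$ are the two triangulations of the vertex figure at $v$, which
consists of four points in a plane. A generic point $z$ of that plane orders
the triangles of $D$, and those of $D'$, so that each comes after the ones
that hide it from $z$.

\begin{lemma}\label{lem:hex}
Let $s$ and $s'$ be shellings of $L$ and $L'$ that differ only in one
consecutive block, which lists $D$, resp.\ $D'$, in the order seen from $z$.
Assume that the disc preceding the block meets $D$ in the edges of
$\partial D$ visible from $z$, and that it is empty if $z\in D$. Then $m$
followed by $\gamma_{s'}$ is homotopic to $\gamma_s$ followed by $m_L$.
\end{lemma}

\begin{proof}
The steps before the block commute with $m$, and those after it commute with
$m_L$. There remains a loop of $|D|+|D'|+2=6$ moves.

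Place $c$ very close to $v$ in the direction of $z$. The facets of the
five-point polytope that are visible from $c$ are the joins of $v$ with the
edges visible from $z$. The affine dependence of $c$, $v$ and a triangle $t$
is given by the barycentric coordinates of $z$ in $t$. So the geometric flip
on these five points adds $t$ along its edges visible from $z$. Since $c$ is
close to $v$, the move $m_L$ is geometric as well.

Our loop thus consists of six flips of this six-point configuration, each
omitting a different point. It is its hexagon.
\end{proof}

\begin{lemma}\label{lem:shell}
The homotopy class of $\gamma_s$ does not depend on the shelling $s$.
\end{lemma}

\begin{proof}
Call two shellings equivalent if their paths are homotopic. Let $D\subset L$
be a triangle, or a quadrilateral of two triangles whose four vertices are
distinct in $T$. There is a Pachner move that subdivides the triangle at a
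new vertex, resp.\ flips the diagonal of the quadrilateral.

Any block of a shelling that lists $D$ is seen from some point $z$, for a
suitable shape of $D$. This is clear for a triangle. In a quadrilateral, the
first triangle is attached along $0$, $1$ or $2$ outer edges. The second is
attached along the diagonal and at most one outer edge, adjacent to the
previous ones. Each of these five cases occurs for a convex quadrilateral.
So Lemma~\ref{lem:hex} converts the shelling into a shelling of $L'$, and
two shellings are equivalent if the converted ones are.

\smallskip\noindent{\bf Step 1: transpositions.}
Suppose that two shellings differ by exchanging two consecutive triangles.
If these have no common edge, the two moves commute. If they form a
quadrilateral as above, the preceding disc is empty, or meets the
quadrilateral in the two outer edges at one end of the diagonal. Take $z$
close to the line of the diagonal, on either side of it. Both shellings are
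then converted into the same one. In both cases they are equivalent.

\smallskip\noindent{\bf Step 2: good links.}
Call $L$ {\em good\/} if any two adjacent triangles form a quadrilateral as
above, and no two edges have the same ends unless they form $\partial L$. We
show that, for a good link, two shellings that start with the same disc $U$
are related by transpositions. We use descending induction on $U$.

Call two addable triangles $t_1,t_2$ compatible if $U\cup t_1\cup t_2$ is a
disc. It suffices to join any two addable triangles by a chain of compatible
pairs. For $U=\emptyset$ this holds because adjacent triangles are
compatible.

Otherwise, incompatible $t_1$ and $t_2$ have a common vertex outside $U$ and
no common edge. Together with $U$ they enclose a region $R$. Since $L$ is
good, $R$ has an edge on $U$, so it contains an addable triangle $t_3$. Each
of the pairs $t_1,t_3$ and $t_3,t_2$ is compatible or encloses a smaller
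region. We conclude by induction on the size of $R$.

\smallskip\noindent{\bf Step 3: arbitrary links.}
Subdivide each triangle $t$ of $L$ at a new vertex $p$. For each edge $e$ of
$t$, subdivide $p*e$ at a new vertex $q$, and call $q*e$ an {\em ear\/}.
Finally, flip all the interior edges of $L$. The resulting link is good. It
remains to show that each shelling can be converted along these moves.

The subdivisions cause no problem. Let $e$ be an interior edge, lying in an
earlier triangle $t$ and a later triangle $t'$. When subdividing
$p*e\subset t$, choose $z$ in the sector at $q$ opposite to $e$. This is
possible however $p*e$ is attached along its other two edges. The ear $q*e$
is then attached along both its edges at $q$.

No neighbour of this ear is added until the ear of $t'$ at $e$, and removing
it from an intermediate disc leaves a disc. By Step 1, we may postpone it
until just before the ear of $t'$. After we have done this for all $e$, the
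two ears at each interior edge are consecutive, and the flips can be
performed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pi1}]
The paths $\gamma_s$ are natural in $T$. Indeed, a move not involving $v$
commutes with all their steps. For a move involving $v$, use
Lemma~\ref{lem:hex} with $z\in D$, and Lemma~\ref{lem:shell}. So, on the
fundamental groupoid of $\Pach(N)$, gluing on the cap is isomorphic to the
identity. Doing this for all vertices of $\partial N$, we find a fixed
triangulation $C$ of $\partial N\times[0,1]$ such that
\begin{equation}\label{eq:collar}
T\mapsto T\cup C\quad\mbox{is isomorphic to the identity of the fundamental
groupoid.}
\end{equation}

A stellar subdivision at an interior simplex is a composite of Pachner
moves: insert the new vertex in an adjacent tetrahedron, and let it absorb
the other tetrahedra of the star one by one. So $T\cup C$ is connected to
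the triangulation in which $T$ is barycentrically subdivided, and the effect
on $C$ does not depend on $T$. By (A3), two triangulations of $N$ that are
homeomorphic relative to the boundary lie in the same component of
$\Pach(N)$. In particular, $\Pach(b)$ is connected.

Let $T_0$ be a triangulation of $b$ and $\Delta$ a tetrahedron of $T_0$ that
is disjoint from $\partial b$. Place a copy of $b$ inside $\Delta$, and
triangulate the shell $C'$ between it and $\partial\Delta$. The shells $C$
and $(T_0\setminus\Delta)\cup C'$ are homeomorphic relative to their
boundaries, so they are connected by Pachner moves. By (\ref{eq:collar}),
gluing on the second shell is surjective on $\pi_1$. Hence
\[
\pi_1\Pach(\Delta)\to\pi_1\big(\Pach(b),T_0\big)
\]
is surjective. Choose $T_0$ with two such tetrahedra. The two images commute
with each other, and each of them is the whole group.
\end{proof}

\section{General position}\label{sec:gp}

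Fix a $3$-ball $b$ with triangulated boundary. Let $\cE$ be the category of
pairs $(X,\tau)$, where $X\in\Mix(b)$ and $\tau$ is a cell of $X$. A
morphism $(X,\tau)\to(X',\tau')$ is a morphism $X\to X'$ that sends $\tau$
into the closure of $\tau'$. The projection to $\Mix(b)$ is cocartesian,
with contractible fibres, and $\Mix(b)$ has a terminal object. So $\cE$ is
contractible.

Let $\Lambda\subset\cE$ be the full subcategory of pairs in which $\tau$ is
not a free cell. The goal of this section is

\begin{proposition}\label{prop:lambda}
The category $\Lambda$ is contractible.
\end{proposition}

We begin with a lemma that involves no manifolds.

\begin{lemma}\label{lem:gp}
Let $\sigma\subset\bbR^3$ be a possibly empty set in general position. Let
$\cH$ be the topological poset of finite sets
$H\subset\bbR^3\setminus\sigma$ with $|H|\geq4$, such that $\sigma\cup H$ is
in general position and one of the following fixed conditions holds.
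\begin{itemize}
\item[(a)] Some prescribed proper faces of $\conv\sigma$ remain faces of
$\conv(\sigma\cup H)$.
\item[(b)] Condition {\rm(a)} holds, $1\leq|\sigma|\leq3$, and $\sigma$ is
not a face of $\conv(\sigma\cup H)$.
\item[(c)] The set $H$ lies in a prescribed open half-space.
\end{itemize}
Then $\cH$ is contractible.
\end{lemma}

\begin{proof}
For an open ball $O$, let $\cH_O$ consist of those $H$ for which the
condition survives the addition of any points of $\overline O$. Each compact
family lies in some $\cH_O$. In (a) and (b) take for $O$ a small ball about
the barycentre of $\sigma$, and in (c) a ball in the half-space. It suffices
to show that $\cH_O\to\cH$ is null-homotopic.

Choose a countable dense set $Q\subset O$ with $\sigma\cup Q$ in general
position. The elements of $\cH$ contained in $Q$ form a discrete poset
$\cH_Q$, which is directed and so contractible. Consider the pairs
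$(H,H')\in\cH_O\times\cH_Q$ of disjoint sets with $\sigma\cup H\cup H'$ in
general position.

For a fixed $H$, the possible $H'$ form a contractible poset. Indeed, given
finitely many of them, a sufficiently general $H''$ yields the zigzags
$H'\subset H'\cup H''\supset H''$. General position is an open condition, so
by (A6) the projection from the pairs to $\cH_O$ is an equivalence. The
zigzag $H\subset H\cup H'\supset H'$ now deforms $\cH_O$ into $\cH_Q$.
\end{proof}

For a wall $\tau$, let $A(\tau)$ be its set of vertices. A morphism in
$\Lambda$ induces an inclusion $A(\tau)\subset A(\tau')$. For a finite set
$I$, let $Z(I)$ be the category of objects $(X,\tau)\in\Lambda$ equipped
with an injection $I\to A(\tau)$. It is contravariant in $I$ with respect to
injections.

Denote by $\sigma\subset A(\tau)$ the image of $I$. Its {\em contact\/} is
the subcomplex $\conv\sigma\cap\partial b$ of $\conv\sigma$, with its
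embedding in $\partial b$. The contact is constant on each component of
$Z(I)$. Let $K_\sigma$ be the union of $\partial b$ and $\conv\sigma$ along
the contact. For $|I|\geq4$, let $\Conf(I)$ be the space of configurations
labelled by $I$ and equipped with a contact.

We denote by $Z(I,J)\subset Z(I\sqcup J)$ and
$\Conf(I,J)\subset\Conf(I\sqcup J)$ the parts where no point of $J$ is a
vertex of $\partial b$.

\begin{lemma}\label{lem:strata}
\begin{itemize}
\item[(i)] For $1\leq|I|\leq3$, the part of $Z(I)$ with a given contact is
equivalent to $\Ball(b;K_\sigma)$. For $|I|\geq4$, the homotopy fibre of
$Z(I)\to\Conf(I)$ over $\sigma$ is $\Ball(b;K_\sigma)$.
\item[(ii)] For $|I|\geq4$, the space $Z(I,J)$ is the homotopy pullback of
$Z(I)$ along $\Conf(I,J)\to\Conf(I)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider the inclusion into $Z(I)$ of the objects with
$\sigma=A(\tau)$. Its comma category over $(X',\tau')$ is a product over the
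$3$-cells of $X'$. If $\tau'$ is a convex cell, the corresponding factor is
$T(A(\tau'),\sigma)$. All the other factors have terminal objects. By
Lemma~\ref{lem:sub} and (A5), the inclusion is an equivalence.

For $|I|\leq3$ the subcategory is the union of the categories
$\Mix(b;K_\sigma)$. For $|I|\geq4$ it is a bundle over $\Conf(I)$ with these
fibres. Now use (\ref{eq:mix}).

(ii) It is enough to treat $J=\{p\}$. The map of homotopy fibres
\[
\Ball(b;K_{\sigma\cup p})\to\Ball(b;K_\sigma)
\]
is obtained by subdividing $\sigma\cup p$ into $\sigma$ and the cones from
$p$ over the facets of $\conv\sigma$ visible from $p$. If there are no such
facets, it is the identity.

Otherwise the visible facets form a disc, whose interior does not meet the
contact. Attach the cones in the order of a shelling of this disc. Each of
them is a tetrahedron attached along the closed star of one of its faces, so
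Lemma~\ref{lem:cell} applies.
\end{proof}

Let $W(I):=\hocolim_JZ(I,J)$, where $J$ runs over the finite sets with at
least four elements and their injections.

\begin{lemma}\label{lem:thick}
For $I\neq\emptyset$ the map $W(I)\to Z(I)$ is an equivalence. The space
$W(\emptyset)$ is contractible.
\end{lemma}

\begin{proof}
We fix the contact of $\sigma$. By Lemma~\ref{lem:strata}(ii) and (A7), the
map
\begin{equation}\label{eq:fib}
W(I)\to\hocolim_J\Conf(I,J)
\end{equation}
has homotopy fibres $\Ball(b;K_{\sigma\cup H})$, where $H$ is the image of
$J$. The sets $H$ that occur are those for which all faces in the contact
remain faces of $\conv(\sigma\cup H)$. We distinguish three cases.

\smallskip\noindent{\bf Case 1: $\sigma$ is solid.}
Here (\ref{eq:fib}) is the pullback of $Z(I)\to\Conf(I)$. The map from its
base to $\Conf(I)$ is an equivalence, by Lemma~\ref{lem:gp}(a) and (A6).

\smallskip\noindent{\bf Case 2: $1\leq|\sigma|\leq3$ and $\sigma$ is not a
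simplex of $\partial b$.}
Let $m:=4-|\sigma|$ be the codimension of $\sigma$. Let $G\simeq O(m)$ be
the group of affine automorphisms of $\bbR^3$ that fix $\sigma$ pointwise.
The base of (\ref{eq:fib}) is the quotient of the poset of
Lemma~\ref{lem:gp}(a) by a free action of $G$, so it is $BG$.

By Lemma~\ref{lem:gp}(b), we do not change the homotopy type if we keep only
the sets $H$ for which $\sigma$ is not a face of $\conv(\sigma\cup H)$. By
Lemma~\ref{lem:sub}(iv) and (A5), we may also add to each object a
refinement in which $\sigma$ is a cell. The link of $\sigma$ in such a
refinement is a linear decomposition of its normal sphere in $\bbR^3$. We
thus get a map of fibration sequences
\[
\begin{array}{ccccc}
\Ball(b;K_{\sigma\cup H})&\longrightarrow&W(I)&\longrightarrow&BG\\
\downarrow&&\downarrow&&\downarrow\\
\Ball(b;K_\sigma\cup\sigma*\lambda)&\longrightarrow&\Ball(b;K_\sigma)
&\longrightarrow&B\Homeo(S^{m-1}).
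\end{array}
\]
The lower row is given by Proposition~\ref{prop:link}, (A1) and (A2). The
right vertical map classifies the linear sphere bundle, so it is an
equivalence by (A2).

To compare the fibres, take for $H$ the vertices of an $m$-simplex that
crosses $\conv\sigma$ in an interior point, and add points inside the convex
hull if needed. Let $\lambda$ be the boundary of that simplex. Then
$\conv(\sigma\cup H)=\sigma*\lambda$, and the left vertical map is the
identity. Hence the middle map is an equivalence.

\smallskip\noindent{\bf Case 3: $\sigma$ is a simplex of $\partial b$,
possibly empty.}
For $\sigma\neq\emptyset$, the corresponding part of $Z(I)$ is
$\Ball(b;\partial b)$, which has a terminal object. So in this case we must
show that the corresponding part of $W(I)$ is contractible.

Add a point $p$ that is not a vertex of $\partial b$. By Cases 1 and 2, the
corresponding part of $W(I\sqcup p)$ is $\Ball(b;\partial b\cup\sigma*p)$.
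It is contractible by Proposition~\ref{prop:whisker}. By
Lemma~\ref{lem:strata}(ii), the map $W(I\sqcup p)\to W(I)$ is an equivalence
on the fibres of (\ref{eq:fib}). It remains to compare the bases.

They are the quotients, by the stabilizer of $\sigma$, of the posets of all
possible $(p,H)$, resp.\ $H$. For $\sigma=\emptyset$ both posets are
contractible, by Lemma~\ref{lem:gp}(a) and (A6).

For $\sigma\neq\emptyset$, the condition is that the points lie in an open
half-space whose boundary contains $\sigma$. Adding the choice of such a
half-space changes neither homotopy type, because the choices form a convex
set. Both posets then become bundles over the sphere of these half-spaces.
Their fibres are contractible, by Lemma~\ref{lem:gp}(c) and (A6). So the map
of the bases is an equivalence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lambda}]
Let $I$ run over the non-empty finite sets and their injections. The map
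$\hocolim_IZ(I)\to\Lambda$ is an equivalence, since its fibre over
$(X,\tau)$ is the poset of non-empty subsets of $A(\tau)$. By
Lemma~\ref{lem:thick}, the map $\hocolim_IW(I)\to\Lambda$ is an equivalence
too. But it factors, by forgetting $I$, through the contractible space
$W(\emptyset)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Proposition~\ref{prop:pi1} and the theorems of Hurewicz and Whitehead,
the first claim of Theorem~\ref{thm:main} follows once we show that each
$\Pach(b)$ is acyclic. Let $k\geq1$, and assume that
$\widetilde H_i\Pach(c)=0$ for all $i<k$ and all balls $c$. Fix an oriented
ball $b$ and put
\[
G:=H_k\Pach(b).
\]
We must prove that $G=0$.

Let $S$ be the diagonal of the singular nerve of $\Mix(b)$. It is a
contractible simplicial set. Let $S_0\subset S$ be the part that corresponds
to $\Pach(b)$. For a simplex $\theta$ of $S$, denote by $X_\theta$ its last
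vertex. We define a coefficient system on $S$ by
\[
{\mathcal G}(\theta):=\bigoplus_{c\ {\rm a\ free\ cell\ of}\ X_\theta}G .
\]
A morphism sends each free cell $c$ into a free cell $c'$, and it maps the
summand of $c$ identically to the summand of $c'$.

\begin{lemma}\label{lem:leray}
One has $H^*(S;{\mathcal G})=0$.
\end{lemma}

\begin{proof}
Consider the Leray spectral sequence of the pair $(\cE,\Lambda)$ over $S$,
with coefficients in $G$. The fibre of $\cE$ over the barycentre of
$\theta=(X_0\to\cdots\to X_q)$ is the poset of sequences
$(\tau_0,\ldots,\tau_q)$ in which each $\tau_i$ maps into the closure of
$\tau_{i+1}$. The fibre of $\Lambda$ is the part where $\tau_q$ is not free.

Subdivided closed cells are contractible. So the projection to $\tau_q$
identifies this pair, up to homotopy, with the pair formed by $X_q$ and the
complement of its open free cells. The cohomology of the latter pair is
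${\mathcal G}(\theta)$, placed in degree $3$.

The transition maps are those of ${\mathcal G}$, because the orientation
class of a cell $c\subset c'$, extended by zero, is the orientation class of
$c'$. Hence $H^*(S;{\mathcal G})=H^{*+3}(\cE,\Lambda;G)$. This group
vanishes by Proposition~\ref{prop:lambda}.
\end{proof}

For $X\in\Mix(b)$, let
\[
F(X):=\prod_{c\ {\rm free}}\Pach(c)
\]
be the category of ways to fill the free cells of $X$ with convex ones. It
is a functor of $X$. Indeed, given $X\to X'$, a filling of $X$ restricts to
a filling of each free cell of $X'$.

Let $\pi:\widetilde S\to S$ be the corresponding Grothendieck construction,
and let $g:\widetilde S\to S_0$ send a filling to the filled complex. Over
$S_0$ the map $\pi$ is an isomorphism, and $g$ agrees with it.

The preimage under $\pi$ of a closed simplex $\theta$ is equivalent to
$F(X_\theta)$. By the induction hypothesis and the K\"unneth formula, its
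reduced homology vanishes below degree $k$, and
\begin{equation}\label{eq:kunneth}
H_kF(X_\theta)=\bigoplus_{c\ {\rm free}}H_k\Pach(c).
\end{equation}
Filling the other cells in any way gives maps $H_k\Pach(c)\to G$. They do
not depend on the choice, because the spaces of fillings are connected. They
define a map of coefficient systems from (\ref{eq:kunneth}) to
${\mathcal G}$. Followed by the sum $\Sigma:{\mathcal G}(\theta)\to G$, this
is the map induced by $g$.

By acyclic carriers, there is a chain map $s$ from the $k$-skeleton of $S$
to $\widetilde S$ that sends each simplex into its preimage, and that is
inverse to $\pi$ on $S_0$. The obstruction to extending it is the cocycle
$\theta\mapsto[s\,\partial\theta]$ of degree $k+1$, with values in
(\ref{eq:kunneth}). Let $\kappa\in C^{k+1}(S;{\mathcal G})$ be its image. By
Lemma~\ref{lem:leray}, $\kappa=\delta\eta$ for some
$\eta\in C^k(S;{\mathcal G})$.

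Let $z$ be a $k$-cycle in $S_0$. Since $S$ is contractible, $z=\partial w$
for a chain $w$ in $S$. In the group $G$ we then have
\[
[z]=[g\,s\,\partial w]=\Sigma\kappa(w)=\Sigma\eta(z)=0 .
\]
The last equality holds because ${\mathcal G}$ vanishes on $S_0$. So $G=0$,
which completes the induction. We have proved that $\Pach(b)$ is
contractible.

The comma category of $\Pach(M;K)\subset\Mix(M;K)$ over $X$ is the product
of the categories $\Pach(c)$, over the free cells $c$ of $X$, with posets
that have a largest element. By (A5), the inclusion is an equivalence. For
closed $M$, equivalence (\ref{eq:mix}), (A1) and (A2) now give
\[
\Pach(M)\simeq\Ball(M)\simeq B\PL(M)\simeq B\Diff(M).
\]
The last claim of Theorem~\ref{thm:main} follows from
Proposition~\ref{prop:cells}. \qed

\appendix

\section{Results used in the text}

\noindent{\bf (A1)} {\em Mn\"ev's theorem\/} \cite[Theorem A]{mnev}. By the
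Alexander trick, an assembly is realized by a contractible space of PL
homeomorphisms. The resulting tautological map $\Ball(M)\to B\PL(M)$ is an
equivalence for each compact PL manifold $M$.

\smallskip\noindent{\bf (A2)} {\em Low dimensions.} For $d\leq3$ the maps
$O(d)\to\Homeo(S^{d-1})\leftarrow\PL(S^{d-1})$ are equivalences, and the
group of PL homeomorphisms of $S^{d-1}\times[0,1]$ that fix one end
pointwise is contractible. For a closed $3$-manifold,
$\PL(M)\simeq\Diff(M)$. The three-dimensional statements are forms of the
Smale conjecture, proved by Hatcher \cite[Appendix]{hatcher}. The others are
classical.

\smallskip\noindent{\bf (A3)} {\em The relative Alexander theorem\/}
\cite[Theorem 3.2.B]{turaev-viro}. Two simplicial triangulations of a
compact PL manifold that agree on the boundary are related by stellar
subdivisions at interior simplices and their inverses.

\smallskip\noindent{\bf (A4)} {\em Secondary polytopes\/}
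\cite[Chapter 7]{gkz}, \cite[Chapter 5]{dlrs}. The regular subdivisions of a
solid configuration $A\subset\bbR^3$ form the face poset of a polytope of
dimension $|A|-4$. Its normal fan, the secondary fan, decomposes the space
of functions $h$ modulo affine ones according to $S(h)$. If $|A|\leq6$, all
subdivisions are regular.

\smallskip\noindent{\bf (A5)} {\em The Vietoris theorem\/} \cite{smale}. A
proper semialgebraic surjection of locally compact semialgebraic sets with
$(k-1)$-connected fibres is $k$-connected.

We use it to apply Theorem A to our topological categories. Their spaces of
chains of morphisms are disjoint unions of locally compact semialgebraic
sets, by Lemma~\ref{lem:sub}(ii). Over each component, the comma categories
in question form the product of a fixed contractible space with a proper
semialgebraic family of finite contractible complexes. So the projection of
the comma construction is an equivalence in each simplicial degree, which is
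what Quillen's proof needs.

\smallskip\noindent{\bf (A6)} {\em Microfibrations\/}
\cite[Lemma 2.2]{weiss}. A Serre microfibration with weakly contractible
fibres is an equivalence. This applies to a family of spaces cut out of a
product by open conditions.

\smallskip\noindent{\bf (A7)} {\em Puppe's theorem\/} \cite{puppe}. If all
naturality squares of a map of diagrams $Y_i\to B_i$ are homotopy cartesian,
then each $Y_i$ is the homotopy pullback of $\hocolim Y\to\hocolim B$ along
$B_i\to\hocolim B$.

\end{document}
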